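\documentclass[11pt]{amsart}
\usepackage{mathrsfs}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{definition}[equation]{Definition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}

\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\numberwithin{equation}{section}

\newcommand{\A}{{\mathscr{A}}}
\newcommand{\RR}{{\mathscr{R}}}
\newcommand{\UU}{{\mathscr{U}}}
\newcommand{\LL}{{\mathscr{L}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\N}{{\mathbb{N}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\QQ}{{\overline{Q}}}
\newcommand{\al}{{\alpha}}
\newcommand{\be}{{\beta}}
\newcommand{\g}{{\gamma}}
\newcommand{\la}{{\lambda}}
\newcommand{\ka}{{\kappa}}
\newcommand{\ep}{{\epsilon}}
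\newcommand{\gl}{{\mathfrak{gl}}}
\newcommand{\ot}{\otimes}
\newcommand{\too}{\longrightarrow}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Reflections and Hamiltonian reductions for quivers]
{Reflections and Hamiltonian reductions for quivers:
reducedness and the quantum Deligne--Simpson problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct reflection isomorphisms between Hamiltonian reductions
for quivers, classical or quantum, at all values of the parameters.
We deduce that every such reduction is either zero or a domain.
In particular, all quiver schemes are reduced.
We also prove that a quantum reduction is nonzero if and only if the
Kac--Kazhdan condition holds. This solves an additive
Deligne--Simpson problem for enveloping algebras.
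\end{abstract}

\maketitle

\section{\bf Introduction}

Let $Q$ be a quiver and $\al$ a dimension vector.
The representations of dimension $\al$ of the deformed preprojective
algebra $\Pi_\la$ of \cite{CBH} form a fiber of a moment map.
The invariant functions on this fiber form an algebra
$\RR_{\la,0}(\al)$, the classical Hamiltonian reduction, whose spectrum
is called a quiver scheme. Replacing functions by differential
operators gives algebras $\RR_{\la,\nu}(\al)$ with $\nu\neq0$,
the quantum Hamiltonian reductions introduced by Holland in \cite{Ho}.
In this paper we answer two questions about these algebras,
with no assumption on $Q$, $\al$ or $\la$.

The first question is whether quiver schemes are reduced.
Crawley-Boevey proved in \cite{CB2} and \cite{CB3} that the underlying
varieties are irreducible and normal, and it has since been customary
to impose the reduced structure; see for example \cite{BS}.
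The scheme itself is known to be reduced when $\Pi_\la$ has a simple
module of dimension $\al$ (\cite{CB1}), for the dimension vectors
attached to symmetric powers of Kleinian singularities
(\cite{GG2}, \cite{EGGO}), and more generally when the moment map is
flat (Zhou \cite{Zh}). As far as we know, the general case has remained
open. We prove in Theorem \ref{domain} that $\RR_{\la,\nu}(\al)$ is
always either zero or a Noetherian domain. Thus every quiver scheme is
reduced and normal. The same then holds for any stability condition.

The second question is when $\RR_{\la,\nu}(\al)$ is nonzero.
For $\nu=0$, this happens if and only if $\al$ is a sum of positive
roots orthogonal to $\la$ (\cite{CB1}). For star-shaped quivers,
that criterion decides whether there are matrices with sum zero in
prescribed closures of conjugacy classes (\cite{CB4}).
For $\nu\neq 0$, the algebra was described in \cite{Ho} when the moment
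map is flat, and by Bezrukavnikov and Losev \cite{BL} for framed quivers
and Zariski generic $\la$. Sufficient conditions for its vanishing
follow from the work of McGerty and Nevins \cite{MN}.
Let $q$ be the Tits form of $Q$. We prove in Theorem \ref{nonzero} that
$\RR_{\la,1}(\al)\neq0$ if and only if $\al$ is an ordered sum of
multiples of positive roots in which every partial sum $\g$ satisfies
$\la\cdot\g=q(\g)$. When $Q$ has no edge-loop, this is exactly the
condition of Kac and Kazhdan \cite{KK} for a simple module to occur in
a Verma module over the Kac--Moody algebra of $Q$.

Our method resembles, and borrows notation from,
Gan's reflection functors for the wreath product
algebras $\A_{n,\la,\nu}$ of \cite{GG1}. Gan \cite{Ga} reflects in all
factors of a tensor power at once, using maps $\pi_p$ and $\mu_p$ which
commute up to transpositions. His functor is an equivalence when certain
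shifted Jucys--Murphy elements are invertible.
The same commutation relations hold for matrices of differential
operators. We take the composition of all the $\pi_p$ and $\mu_p$,
antisymmetrize it, and compute its partial traces.
This gives a reflection isomorphism under a condition like Gan's.
It also shows what to do when the condition fails: the algebra is then
isomorphic to the reduction for a dimension vector lying strictly
between $\al$ and its reflection.
So we can always pass to the fundamental region.

Reflection isomorphisms were known earlier for varieties
(\cite{CB2}, \cite{Ma}), for spherical symplectic reflection algebras
(\cite{EGGO}), and for sheaves of algebras on smooth quiver varieties
(\cite{BL}). The plan of passing to the fundamental region, and the
analysis of that region, are due to Crawley-Boevey.
What we add is control of the whole algebra at the special parameters.

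The sections are arranged as follows.
In Section 2, we define the algebras and construct the reflection
isomorphisms. The lemmas stated there are proved in Section 3.
In Section 4, we prove that the reductions are domains.
In Section 5, we determine when they are nonzero.
In Section 6, we apply this to enveloping algebras and to symplectic
reflection algebras.

\section{\bf Construction of the reflection isomorphisms}

\subsection{}
The ground field is $\C$, and $\N=\{0,1,2,\ldots\}$.
Let $Q$ be a finite quiver with vertex set $I$; edge-loops are allowed.
An edge $a$ goes from $t(a)$ to $h(a)$. The double $\QQ$ has in addition
an opposite edge $a^*$ for each $a\in Q$. For $\al,\be\in\Z^I$, put
$$ q(\al):=\sum_{i\in I}\al_i^2-\sum_{a\in Q}\al_{t(a)}\al_{h(a)},
\qquad (\al,\be):=q(\al+\be)-q(\al)-q(\be). $$
Let $\ep_i$ be the coordinate vectors, and write $\widehat\al\in\C^I$ for
the vector with coordinates $(\al,\ep_i)$.
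For a vertex $i$ without edge-loop and $\la\in\C^I$, put
$$ s_i\al:=\al-(\al,\ep_i)\ep_i, \qquad r_i\la:=\la-\la_i\widehat{\ep_i}.$$
Then $r_i\la\cdot s_i\al=\la\cdot\al$.
If $\al\in\N^I$ and $(\al,\ep_i)>0$, then $\al_i>0$ and there is no
edge-loop at $i$.

The fundamental region consists of the nonzero $\al\in\N^I$ with
connected support such that $(\al,\ep_i)\leq0$ for all $i$.
The roots are the vectors obtained by sequences of reflections from the
fundamental region, or from the $\ep_i$ with no edge-loop at $i$.
By Kac's theorem \cite{Ka}, the positive roots are the dimension vectors
of the indecomposable representations of $Q$.
The reflection $s_i$ permutes the positive roots other than $\ep_i$.
The height of $\al$ is $\sum_i\al_i$.

\subsection{}
Fix $\al\in\N^I$, $\la\in\C^I$ and $\nu\in\C$.
Let $V_i:=\C^{\al_i}$ and $G:=\prod_i GL(V_i)$.
Let $D=D(\al)$ be the algebra generated by symbols $b_{xy}$, where
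$b\in\QQ$, $1\leq x\leq\al_{h(b)}$ and $1\leq y\leq \al_{t(b)}$, subject to
$$ [a^*_{xy},a_{zu}]=\nu\,\delta_{xu}\delta_{yz} \qquad (a\in Q), $$
with all other pairs of generators commuting.
We regard each $b$ as a matrix with entries in $D$.
The algebra $D$ is filtered by degree, and $\gr D$ is the coordinate
ring of the space of representations of $\QQ$ of dimension $\al$.
The group $G$ acts on $D$ by change of basis.
A covariant with values in a $G$-module $M$ is an element of $(D\ot M)^G$.

For each $i\in I$, define the square matrix
$$ N^i:=\sum_{\{a\in Q\mid h(a)=i\}}aa^*-\sum_{\{a\in Q\mid t(a)=i\}}a^*a
+\nu\al_i-\la_i. $$
The commutator with $N^i_{xy}$ is $\nu$ times the action of a matrix
unit of $\gl(V_i)$. Explicitly, if $f$ and $g$ are $GL(V_i)$-covariants with
values in $V_i$ and $\End V_i$ respectively, then
\begin{equation}\label{moment}
[N^i_{xy},f_z]=\nu\,\delta_{yz}f_x,\qquad
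[N^i_{xy},g_{zu}]=\nu(\delta_{yz}g_{xu}-\delta_{xu}g_{zy}).
\end{equation}
Let $J$ be the left ideal of $D$ generated by the entries of all the $N^i$.
These entries commute with $D^G$, so $J^G$ is a two-sided ideal of $D^G$.

\begin{definition}
The Hamiltonian reduction is the algebra
$\RR_{\la,\nu}(\al):=D^G/J^G=(D/J)^G$.
For $\al\in\Z^I\setminus\N^I$, we set $\RR_{\la,\nu}(\al):=0$.
\end{definition}

This algebra depends only on the restriction of $Q$ and $\la$ to the
support of $\al$. The substitution $a\mapsto a^*$, $a^*\mapsto -a$ shows
that it is unchanged when an edge is reversed.
There is a surjection $\RR_{0,0}(\al)\to\gr\RR_{\la,\nu}(\al)$.
The defining relations give
\begin{equation}\label{tracesum}
\sum_{i\in I}\tr N^i=\nu q(\al)-\la\cdot\al.
\end{equation}
Hence $\RR_{\la,\nu}(\al)=0$ unless
\begin{equation}\label{casimir}
\la\cdot\al=\nu q(\al).
\end{equation}

If $\al_j=1$ and (\ref{casimir}) holds, then the generator $N^j$ is
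redundant by (\ref{tracesum}). So is the factor $GL(V_j)$, since the
scalars in $G$ act trivially. As in \cite{CB1}, it follows that
reductions for framed quivers are included: one replaces the framing
by a new vertex of dimension $1$, with one edge for each
basis vector of the framing spaces.

\subsection{}
Let $i$ be a vertex without edge-loop. Reversing edges, we make it a sink.
Let
$$ U:=\bigoplus_{\{a\in Q\mid h(a)=i\}}V_{t(a)},\qquad w:=\dim U,
\qquad v:=\al_i, $$
so that $(\al,\ep_i)=2v-w$. The edges $a$ with head $i$ assemble to a
$v\times w$ matrix $\pi$, and their opposites to a $w\times v$ matrix $\mu$.
The entries of $\pi$ and $\mu$ generate a subalgebra $D_i$ of $D$.
For $\ka\in\C$, let $J_i$ be the left ideal of $D_i$ generated by the
entries of $\pi\mu+\nu v-\ka$, and put
$$ B(v,\ka):=(D_i/J_i)^{GL(V_i)}. $$
In this subsection and in the next, $U$ and $\nu$ are fixed,
while $v$ and $\ka$ vary.

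For a matrix $b$, write $b_p$ for its action in the $p$-th factor of a
tensor product, and write $s_{pk}$ for the transposition of two factors.
For $p\neq k$, the relations of $D_i$ read
\begin{equation}\label{gan}
\pi_p\pi_k=\pi_k\pi_p,\qquad \mu_p\mu_k=\mu_k\mu_p,\qquad
\pi_p\mu_k=\mu_k\pi_p-\nu s_{pk}.
\end{equation}
These are the relations of \cite[Lemma 2.2(iii),(iv)]{Ga}.
The $w\times w$ matrix $X=\mu\pi$ satisfies
$X_1(X_2+\nu s_{12})=\mu_1\mu_2\pi_1\pi_2$.
The right hand side is symmetric in $1$ and $2$, so
\begin{equation}\label{env}
[X_1,X_2]=\nu(X_2-X_1)s_{12}.
\end{equation}

Let $\UU$ be the algebra generated by the entries of an abstract
$w\times w$ matrix $X$ subject to (\ref{env}).
For $\nu=0$ it is a polynomial ring. For $\nu\neq0$ it is the enveloping
algebra of $\gl_w$, with matrix units $-X_{xy}/\nu$.
We have a homomorphism $\UU\to D_i$, $X\mapsto\mu\pi$. Put
$$ T_k:=\sum_{p<k}s_{pk},\qquad
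A_k:=\sum_{\sigma\in S_k}\mathrm{sgn}(\sigma)\sigma, $$
and define elements of $\UU\ot\End(U^{\ot k})$ by
$$ Y_k:=X_1(X_2+\nu T_2)\cdots(X_k+\nu T_k),\qquad \Omega_k:=Y_kA_k. $$
Thus $\Omega_0=1$, and $\Omega_k=0$ for $k>w$.

\begin{definition}
For $v\in\Z$ and $\ka\in\C$, let $C(v,\ka)$ be the quotient of $\UU$ by
the relations
$$ X^2=\ka X,\qquad \tr X=v\big(\ka+\nu(w-v)\big). $$
\end{definition}

The next four lemmas will be proved in Section 3.

\begin{lemma}\label{capelli}
The image of $Y_k$ under $\UU\to D_i$ is
$\mu_1\cdots\mu_k\pi_1\cdots\pi_k$.
The element $Y_k$ commutes with $S_k$ in $\UU\ot\End(U^{\ot k})$.
\end{lemma}

\begin{lemma}\label{presentation}
For $v\geq0$, the map $X\mapsto\mu\pi$ identifies $B(v,\ka)$ with the
quotient of $C(v,\ka)$ by the ideal generated by the entries of
$\Omega_{v+1}$.
\end{lemma}

Write $\tr_k$ for the partial trace over the $k$-th tensor factor.

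\begin{lemma}\label{partial}
For $v\in\Z$ and $k\geq0$, we have in $C(v,\ka)\ot\End(U^{\ot k})$:
$$ \tr_{k+1}\Omega_{k+1}=(v-k)\big(\ka+\nu(w-v-k)\big)\,\Omega_k. $$
\end{lemma}

\begin{lemma}\label{free}
Set $B(v,\ka):=0$ for $v<0$. We have $C(v,\ka)=B(v,\ka)$ in each of the
following cases:

{\rm (i)} $2v\geq w$;

{\rm (ii)} $2v<w$, and $\ka+m\nu\neq0$ for $m=1,\ldots,w-2v-1$.
\end{lemma}

The entries of $\Omega_k$ are Capelli minors, and Lemma \ref{capelli} is a
form of the higher Capelli identity; see \cite{Ok}.
For $\nu=\ka=0$, Lemma \ref{free}(i) also follows from the known equations
of the variety of matrices of square zero; see \cite{St}.

\subsection{}
We now return to the whole quiver.

\begin{theorem}\label{reflection}
Let $\al\in\N^I$, and let $i$ be a vertex with $h:=(\al,\ep_i)>0$.

{\rm (i)} There is a surjective homomorphism
$\RR_{\la,\nu}(\al)\to\RR_{r_i\la,\nu}(s_i\al)$.
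It is an isomorphism if $\la_i\neq m\nu$ for $m=1,\ldots,h-1$.

{\rm (ii)} If $\la_i=m\nu$ for an integer $m$ with $1\leq m\leq h-1$, then
$$ \RR_{\la,\nu}(\al)\cong\left\{\begin{array}{ll}
\RR_{r_i\la,\nu}(\al-m\ep_i) & \mbox{ if } 2m\leq h,\\
\RR_{\la,\nu}(\al-(h-m)\ep_i) & \mbox{ if } 2m\geq h.
\end{array}\right. $$
\end{theorem}

\begin{proof}
Write $D=D_i\ot D'$ and $G=GL(V_i)\times G'$.
For $j\neq i$, the edges with head $i$ enter $N^j$ only through terms
$-a^*a$, and $a^*a$ is a diagonal block of $X$.
So $N^j$ can be regarded as a matrix over $\UU\ot D'$, and as such it does
not depend on $v$. For a $GL(U)$-equivariant quotient $S$ of $\UU$, let
$\RR(S,\la)$ be the algebra of $G'$-invariants in the quotient of
$S\ot D'$ by the left ideal generated by the entries of the $N^j$,
$j\neq i$. These entries are $GL(V_i)$-invariant, and taking invariants is
exact. Hence
$$ \RR_{\la,\nu}(\al)=\RR(B(v,\la_i),\la). $$

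The algebras $C(v,\ka)$ have two symmetries. First, since
$$ v\big(\ka+\nu(w-v)\big)-w\ka=(w-v)(-\ka+\nu v), $$
the automorphism $X\mapsto X+\ka$ of $\UU$ induces an equivariant
isomorphism
\begin{equation}\label{sym1}
C(v,\ka)\cong C(w-v,-\ka).
\end{equation}
It subtracts $\ka$ from $N^j$ once for each edge from $j$ to $i$.
So for $\ka=\la_i$, it takes the matrices $N^j$ for $\la$ to those
for $r_i\la$. Second, if $\ka=m\nu$ with $m\in\Z$, then the prescribed value
of $\tr X$ is $\nu v(w-v+m)$, and therefore
\begin{equation}\label{sym2}
C(v,\ka)=C(w-v+m,\ka).
\end{equation}

As $2v>w$, Lemma \ref{free}(i) gives $B(v,\la_i)=C(v,\la_i)$.
By (\ref{sym1}) and Lemma \ref{presentation}, this algebra maps onto
$B(w-v,-\la_i)$. Since $w-2(w-v)=h$, Lemma \ref{free}(ii) shows that the
map is bijective under the hypothesis of (i). This proves (i).

In the situation of (ii), we have
$$ B(v,\la_i)=C(w-v+m,\la_i)\cong C(v-m,-\la_i) $$
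by (\ref{sym2}) and (\ref{sym1}). If $2m\leq h$, then $2(v-m)\geq w$.
If $2m\geq h$, then $2(w-v+m)\geq w$; note that $w-v+m=v-(h-m)$.
In either case, Lemma \ref{free}(i) replaces the corresponding $C$ by $B$.
\end{proof}

\begin{example}
Let $Q$ have two edges from $j$ to $i$, and let $\al_j=1$, $\al_i=2$.
Assume (\ref{casimir}). If $\la_i\neq\nu$, then $\RR_{\la,\nu}(\al)=\C$.
If $\la_i=\nu$, then $\RR_{\la,\nu}(\al)$ is a reduction for the dimension
vector $(1,1)$, so it is a filtered deformation of $\C[x,y]^{\pm1}$.
Thus the map in Theorem \ref{reflection}(i) need not be injective.
\end{example}

\subsection{}
We shall need two other ways to pass to smaller data.
The proofs are again in Section 3.

\begin{lemma}\label{cut}
Let $Q$ be the union of subquivers $Q'$ and $Q''$ which have no common
edge and exactly one common vertex $j$.
Assume $\al_j=1$ and {\rm (\ref{casimir})}. Then
$$ \RR_{\la,\nu}(\al)\cong\RR_{\la',\nu}(\al')\ot\RR_{\la'',\nu}(\al''), $$
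where $\al',\al''$ are the restrictions of $\al$ to $Q',Q''$, and
$\la',\la''$ are the parameters which agree with $\la$ away from $j$ and
satisfy {\rm (\ref{casimir})} for $Q',Q''$.
\end{lemma}

The second is a Harish-Chandra projection. It is closely related to
Schedler's coproduct on the quantized necklace algebra \cite{Sc}.

\begin{lemma}\label{hc}
For $\be,\g\in\N^I$, there is a unital homomorphism of filtered algebras
$$ \RR_{\la,\nu}(\be+\g)\too
\RR_{\la-\nu\widehat\g,\nu}(\be)\ot\RR_{\la,\nu}(\g). $$
On symbols, it is induced by restriction to block diagonal matrices.
\end{lemma}

\section{\bf Proofs of lemmas}

{\bf Proof of Lemma \ref{capelli}}:
For $p<k$, the relations (\ref{gan}) give
$\pi_pX_k=X_k\pi_p-\nu\pi_ps_{pk}$. Hence
$$ \pi_1\cdots\pi_{k-1}(X_k+\nu T_k)=X_k\pi_1\cdots\pi_{k-1}
=\mu_k\pi_1\cdots\pi_k, $$
and the first assertion follows by induction on $k$.
By (\ref{gan}), the element $\mu_1\cdots\mu_k\pi_1\cdots\pi_k$ commutes
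with $S_k$. The second assertion does not involve $v$, so we may take
$v=w$. Then $\UU\to D_i$ is injective, because it is injective on symbols.
\qed

\medskip

{\bf Proof of Lemma \ref{presentation}}:
By the fundamental theorems of invariant theory, the map
$\gr\UU\to(\gr D_i)^{GL(V_i)}$ is onto, and its kernel is generated by the
minors of $X$ of size $v+1$. Up to sign, these minors are the symbols of
the nonzero entries of $\Omega_{v+1}$. The image of $\Omega_{v+1}$ in $D_i$ is
$$ \mu_1\cdots\mu_{v+1}A_{v+1}\pi_1\cdots\pi_{v+1}, $$
which vanishes since $A_{v+1}$ is zero on $V_i^{\ot(v+1)}$.
Hence $D_i^{GL(V_i)}$ is the quotient of $\UU$ by the entries of
$\Omega_{v+1}$.

Put $N=\pi\mu+\nu v-\ka$. By complete reducibility, the invariants in $J_i$
are the elements $\sum_{x,y}g_{yx}N_{xy}$, where $g$ is a
$GL(V_i)$-covariant with values in $\End V_i$. By the first fundamental
theorem and induction on degree, such covariants are generated, as a left
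module over the invariants, by the identity matrix and by the matrices
$g_{yx}=\mu_{zx}\pi_{yu}$, where $1\leq z,u\leq w$. The identity matrix gives
$$ \tr N=\tr X-\nu vw+\nu v^2-\ka v. $$
By (\ref{moment}), we have
$\sum_y\pi_{yu}N_{xy}=(N\pi-\nu v\pi)_{xu}=(\pi\mu\pi-\ka\pi)_{xu}$.
So the other generators give the entries of $X^2-\ka X$.
These are the relations defining $C(v,\ka)$. \qed

\medskip

{\bf Proof of Lemma \ref{partial}}:
By (\ref{env}), $X_1$ commutes with $X_p+\nu s_{1p}$ for $p>1$.
It therefore commutes with every factor of $Y_k$, and for $k\geq1$ we get
$Y_kX_1=X_1Y_k=\ka Y_k$. Since $Y_k$ commutes with $S_k$, it follows that
$$ Y_kX_p=\ka Y_k \qquad (1\leq p\leq k). $$
We have $T_{k+1}A_{k+1}=-kA_{k+1}$ and $A_{k+1}=(1-T_{k+1})A_k$. Thus
$$ \Omega_{k+1}=Y_k(X_{k+1}-k\nu)(1-T_{k+1})A_k. $$
Now $\tr_{k+1}s_{p,k+1}=1$ and $\tr_{k+1}(X_{k+1}s_{p,k+1})=X_p$. Hence
\begin{align*}
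\tr_{k+1}\Omega_{k+1}
&=Y_k\Big(\tr X-k\nu w-\sum_{p\leq k}X_p+k^2\nu\Big)A_k\\
&=\Big(v\big(\ka+\nu(w-v)\big)-k\big(\ka+\nu(w-k)\big)\Big)\Omega_k\\
&=(v-k)\big(\ka+\nu(w-v-k)\big)\Omega_k.
\end{align*} \qed

\medskip

{\bf Proof of Lemma \ref{free}}:
We work in $C=C(v,\ka)$, and write $c_k$ for the scalar in
Lemma \ref{partial}. Note that $c_v=0$.
By Lemma \ref{capelli}, $\Omega_k$ lies in
$C\ot\bigwedge^kU\ot\bigwedge^kU^*$.
On $\bigwedge^kU\ot\bigwedge^kU^*$, the partial trace is a nonzero multiple of
contraction. Contraction is the lowering operator of the Lefschetz action
of $\mathfrak{sl}_2$ on $\bigwedge(U\oplus U^*)$, for which
$\bigwedge^kU\ot\bigwedge^kU^*$ has weight $2k-w$.
So the $d$-fold partial trace is injective on this space for
$0\leq d\leq 2k-w$. Taking $d=k-v$ and using $c_v=0$, we obtain
\begin{equation}\label{lefschetz}
\Omega_k=0\qquad\mbox{ if }\ 0\leq v<k\ \mbox{ and }\ k+v\geq w.
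\end{equation}

(i) By (\ref{lefschetz}), $\Omega_{v+1}=0$. Apply Lemma \ref{presentation}.

(ii) The hypothesis says that $c_k\neq0$ for $v<k<w-v$.
For such $k\geq0$, the vanishing of $\Omega_{k+1}$ implies that of $\Omega_k$.
If $v\geq0$, then $\Omega_{w-v}=0$ by (\ref{lefschetz}), and we descend to
$\Omega_{v+1}=0$. If $v<0$, we descend from $\Omega_{w+1}=0$ to
$\Omega_0=0$, so $C=0$. \qed

\medskip

{\bf Proof of Lemma \ref{cut}}:
We have $D(\al)=D(\al')\ot D(\al'')$. As noted after (\ref{casimir}),
the generator $N^j$ and the factor $GL(V_j)$ can be omitted in each of the
three reductions. Every remaining generator, and every remaining factor
of $G$, involves only one of the two tensor factors. \qed

\medskip

{\bf Proof of Lemma \ref{hc}}:
Write $V_i=V_i^1\oplus V_i^2$, with summands of dimensions $\be_i$ and
$\g_i$, and cut each matrix $b$ into blocks $b^{11},b^{12},b^{21},b^{22}$.
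Grade $D=D(\be+\g)$ by giving degree $1$ to the entries of the $b^{12}$,
degree $-1$ to those of the $b^{21}$, and degree $0$ to the others.
The subalgebra $D^0$ of degree $0$ contains $D^G$.
Generators of degree $1$ commute with each other, and so do generators of
degree $-1$. Both kinds commute with the generators of degree $0$,
which generate $D(\be)\ot D(\g)$.

Order monomials with the generators of degree $-1$ on the left and those
of degree $1$ on the right. We find that
$D^0=\big(D(\be)\ot D(\g)\big)\oplus K$, where
$$ K=D^0\cap\sum D\,b^{12}_{xy}=D^0\cap\sum b^{21}_{xy}\,D. $$
So $K$ is a two-sided ideal of $D^0$. The projection $\phi$ along $K$ is a
filtered homomorphism, and it has the stated effect on symbols.

We compute $\phi$ on the diagonal blocks of $N=N^i$. The products
$a^{21}(a^*)^{12}$ and $(a^*)^{21}a^{12}$ have entries in $K$. Reordering gives
$$ \phi\big(a^{12}(a^*)^{21}\big)=-\nu\g_{t(a)},\qquad
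\phi\big((a^*)^{12}a^{21}\big)=\nu\g_{h(a)}. $$
Let $N'$ be the matrix $N^i$ for $(\la-\nu\widehat\g,\be)$, and $N''$ the one
for $(\la,\g)$. Since
$(\g,\ep_i)=2\g_i-\sum_{\{b\in\QQ\mid h(b)=i\}}\g_{t(b)}$, we obtain
\begin{equation}\label{blocks}
\phi(N^{11})=N'-\nu\g_i,\qquad \phi(N^{22})=N''+\nu\be_i.
\end{equation}

The space $J^G$ is spanned by the elements $\sum_{x,y}g_{yx}N_{xy}$, where
$i\in I$ and $g$ is a covariant with values in $\End V_i$.
If $N_{xy}$ is an entry of $N^{12}$, then $g_{yx}N_{xy}\in K$.
If it is an entry of $N^{21}$, then $N_{xy}g_{yx}\in K$, and (\ref{moment})
gives $\phi(g_{yx}N_{xy})=\nu\phi(g_{yy}-g_{xx})$.
The sum of these last terms is
$\nu\g_i\tr\phi(g^{11})-\nu\be_i\tr\phi(g^{22})$.
It cancels the contribution of the scalars in (\ref{blocks}). Hence
$$ \phi\Big(\sum_{x,y}g_{yx}N_{xy}\Big)
=\sum_{x,y}\phi(g^{11}_{yx})N'_{xy}+\sum_{x,y}\phi(g^{22}_{yx})N''_{xy}. $$
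As $\phi$ is equivariant for the block diagonal subgroup of $G$,
it induces the required homomorphism. \qed

\section{\bf Reducedness of the Hamiltonian reductions}

\subsection{}
Let $Z(\al)$ be the zero fiber of the moment map, that is, the scheme
$\Spec(D/J)$ for $\la=0$ and $\nu=0$. By (\ref{tracesum}), it is defined by
$\dim G-1$ equations. We call it a complete intersection if its
codimension is $\dim G-1$. In that case the symbols of the generators of
$J$ form a regular sequence, and
\begin{equation}\label{pbw}
\gr\RR_{\la,\nu}(\al)=\RR_{0,0}(\al)\qquad
\mbox{ whenever (\ref{casimir}) holds}.
\end{equation}
For $\nu\neq0$ see \cite[\S2]{Ho}; for $\nu=0$ this is the corresponding
standard fact about commutative rings.

For an affine Dynkin quiver, we write $\delta$ for the minimal positive
imaginary root. We include the quiver with one vertex and one edge-loop.
The following is a restatement of results of Crawley-Boevey.

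\begin{proposition}\label{cases}
Let $\al$ be in the fundamental region, with support $Q$.
Then one of the following holds.
\begin{itemize}
\item[{\rm (a)}] $Z(\al)$ is a reduced and irreducible complete intersection.
\item[{\rm (b)}] $Q$ is obtained from an affine Dynkin quiver by joining a
new vertex $j$ to an extending vertex by one edge, and $\al=\ep_j+m\delta$
with $m\geq2$.
\item[{\rm (c)}] $Q$ is affine Dynkin, and $\al=m\delta$ with $m\geq2$.
\item[{\rm (d)}] $Q$ is a union of subquivers $Q'$ and $Q''$ as in
Lemma \ref{cut}, with $\al_j=1$, and each of them has an edge.
\end{itemize}
\end{proposition}

\begin{proof}
If $\al$ is the dimension vector of a simple $\Pi_0$-module, then (a) holds
by \cite[Theorem 1.2]{CB1}. Otherwise, apply \cite[Theorem 8.1]{CB1} with
$\la=0$. It says that either (c) holds, or there is a partition
$I=I'\sqcup I''$ with exactly one edge between the two parts, joining
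$j\in I'$ to $j'\in I''$, such that $\al_j=1$ and one of the following is true:
\begin{itemize}
\item $\al_{j'}=1$;
\item the quiver on $I''$ is affine Dynkin with extending vertex $j'$,
and $\al$ restricts on it to $m\delta$ with $m\geq2$.
\end{itemize}
If the full subquiver on $I'$ has an edge, take it for $Q'$; then (d) holds.
If not, then $I'=\{j\}$. Now $(\al,\ep_j)\leq0$ excludes $\al_{j'}=1$,
and (b) holds.
\end{proof}

\begin{proposition}\label{base}
In cases {\rm (a)}, {\rm (b)} and {\rm (c)}, the algebra $\RR_{0,0}(\al)$
is a domain, and {\rm (\ref{pbw})} holds.
\end{proposition}

\begin{proof}
Case (a) is clear. In cases (b) and (c), we use the decomposition theorem
\cite[Theorem 1.1]{CB2}, together with \cite[Theorem 9.1]{CB1}. They say that
taking direct sums identifies the reduced scheme of $\Spec\RR_{0,0}(\al)$ with
the $m$-th symmetric power of the irreducible surface $\Spec\RR_{0,0}(\delta)$.

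In case (b), the scheme $Z(\al)$ is a reduced complete intersection by
\cite[Theorem 1.1 and \S3]{GG2}. So (\ref{pbw}) holds, and
$\RR_{0,0}(\al)$ is a domain of dimension $2m$.

In case (c), setting the new edge of (b) and its opposite to zero gives a
surjection $\RR_{0,0}(\ep_j+m\delta)\to\RR_{0,0}(m\delta)$.
The source is a domain and the dimensions agree, so it is an isomorphism.
It follows that the map
$\RR_{0,0}(m\delta)\to\RR_{0,0}(\delta)^{\ot m}$ given by direct sums
is injective. Now assume (\ref{casimir}), that is, $\la\cdot\delta=0$.
Since $\widehat\delta=0$, Lemma \ref{hc} gives a filtered homomorphism
$\RR_{\la,\nu}(m\delta)\to\RR_{\la,\nu}(\delta)^{\ot m}$.
There are simple $\Pi_0$-modules of dimension $\delta$, so $\delta$ falls under
case (a). Thus the injective map above factors as
$$ \RR_{0,0}(m\delta)\too\gr\RR_{\la,\nu}(m\delta)\too
\RR_{0,0}(\delta)^{\ot m}. $$
The first arrow is onto, hence bijective.
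\end{proof}

\subsection{}
Define the size of $(Q,\al)$ to be the pair consisting of the number of
edges in the support of $\al$ and the height of $\al$.
We order sizes lexicographically.

\begin{theorem}\label{domain}
For all $Q$, $\al$, $\la$ and $\nu$, the algebra $\RR_{\la,\nu}(\al)$ is
either zero, or has an exhaustive $\N$-filtration whose associated graded
algebra is a finitely generated commutative domain.
In particular, it is zero or a Noetherian domain.
\end{theorem}

\begin{proof}
Over $\C$, a tensor product of commutative domains is a domain.
So the property asserted is preserved by tensor products.
We argue by induction on the size. For $\al=0$ the algebra is $\C$.
We may suppose that $Q$ is the support of $\al$.
If $Q$ is not connected, then $\RR_{\la,\nu}(\al)$ is the tensor product of the
reductions for its components. Thus we may suppose that $Q$ is connected,
and that (\ref{casimir}) holds.

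If $(\al,\ep_i)>0$ for some $i$, then by Theorem \ref{reflection} the algebra is
zero or isomorphic to a reduction of smaller size.
Otherwise, $\al$ is in the fundamental region. In cases (a), (b) and (c) of
Proposition \ref{cases}, we apply Proposition \ref{base}.
In case (d), Lemma \ref{cut} expresses the algebra as a tensor product of two
reductions of smaller size.
\end{proof}

The filtration obtained in this way need not be the one induced from $D$.

For $\nu=0$ and a character $\theta$ of $G$, let
$\mathfrak M_{\la,\theta}(\al)$ be the scheme-theoretic quotient by $G$ of the
$\theta$-semistable locus of $\Spec(D/J)$.
Thus $\mathfrak M_{\la,0}(\al)=\Spec\RR_{\la,0}(\al)$.

\begin{corollary}\label{reduced}
The scheme $\mathfrak M_{\la,\theta}(\al)$ is reduced and normal, for all
$Q$, $\al$, $\la$ and $\theta$.
\end{corollary}

\begin{proof}
For $\theta=0$, the scheme is reduced by Theorem \ref{domain}, and its
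underlying variety is normal by \cite[Theorem 1.1]{CB3}.

In general, a closed point of the quotient comes from an orbit which is
closed in an invariant affine open subset of the representation space.
By the symplectic slice theorem \cite[\S5]{Kn}, the formal neighborhood of
this orbit, with its moment map, is isomorphic to that in the model space
built from the stabilizer and its symplectic slice representation.
Hence the completed local ring of $\mathfrak M_{\la,\theta}(\al)$ at the point
is the completion at the origin of the scheme-theoretic reduction of the
slice by the stabilizer. By \cite[\S4]{CB3} and \cite[\S3]{BS}, the slice is the
representation space of the double of another quiver, and the stabilizer is
its base change group. So the completed local ring is normal by the first
case. Hence so is the local ring.
\end{proof}

\begin{remark}
By the formality theorem of Budur and Zhang \cite{BZ}, the completed local
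rings of moduli schemes of semistable sheaves on a projective K3 surface are
completions of algebras $\RR_{0,0}(\al)$. These moduli schemes are therefore
reduced and normal for every polarization.
Corollary \ref{reduced} concerns only quotients; we make no claim about the
fiber $\Spec(D/J)$ itself.
\end{remark}

\section{\bf Non-vanishing of the quantum reductions}

\subsection{}
For $\nu\neq0$, rescaling the $a^*$ gives
$\RR_{\la,\nu}(\al)\cong\RR_{\la/\nu,1}(\al)$.
In the rest of the paper we take $\nu=1$, and write $\RR_\la(\al)$ for
$\RR_{\la,1}(\al)$.

\begin{definition}\label{linked}
We say that $\al\in\N^I$ is $\la$-linked if $\al=\be_1+\cdots+\be_r$
for some $r\geq0$, where each $\be_k$ is a positive integer multiple of a
positive root, and
$$ \la\cdot(\be_1+\cdots+\be_k)=q(\be_1+\cdots+\be_k)
\qquad\mbox{ for } k=1,\ldots,r. $$
\end{definition}

\begin{theorem}\label{nonzero}
The algebra $\RR_\la(\al)$ is nonzero if and only if $\al$ is $\la$-linked.
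\end{theorem}

We begin with the case $r=1$.

\begin{lemma}\label{onestep}
Let $\al=k\be$, where $\be$ is a positive root and $k\geq1$.
If $\la\cdot\al=q(\al)$, then $\RR_\la(\al)\neq0$.
\end{lemma}

\begin{proof}
We use induction on the size, and suppose that $Q$ is the support of $\al$.
If $\be=\ep_i$ and there is no edge-loop at $i$, then $D=\C$ and
$N^i=k-\la_i=0$, so the algebra is $\C$. Exclude this case.
If $(\be,\ep_i)>0$ for some $i$, then $s_i\be$ is a positive root, and
$r_i\la\cdot s_i\al=q(s_i\al)$. So $\RR_{r_i\la}(s_i\al)\neq0$ by induction.
By Theorem \ref{reflection}(i), this is a quotient of $\RR_\la(\al)$.

Otherwise $\al$ is in the fundamental region, and so is itself a root.
In cases (a), (b) and (c), we apply Proposition \ref{base}.
In case (d), take an indecomposable representation of $Q$ of dimension $\al$.
Its restrictions to $Q'$ and $Q''$ are indecomposable. Indeed, as $\al_j=1$,
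a decomposition of either would have a summand vanishing at $j$, and this
would split off over $Q$. So $\al'$ and $\al''$ are roots.
We conclude by Lemma \ref{cut} and induction.
\end{proof}

\subsection{}
In this subsection, we examine how linkage behaves under reflections.
The argument is the usual one for the Bruhat order.

Let $P:=\C^I\oplus\C^I$. We place parameters $\la$ in the first summand and
dimension vectors in the second. For $\xi=(\la,\be)\in P$ and $\g\in\Z^I$, put
$$ \langle\xi,\g\rangle:=\la\cdot\g+(\be,\g),\qquad
s_i\xi:=\xi-\langle\xi,\ep_i\rangle\ep_i. $$
Then $\langle s_i\xi,s_i\g\rangle=\langle\xi,\g\rangle$.
Write $\xi\to\eta$ if $\g=\xi-\eta$ is a positive integer multiple of a
positive root and $\langle\xi,\g\rangle=q(\g)$. We call this a step.
Write $\xi\succeq\eta$ if there is a sequence of steps, possibly empty,
from $\xi$ to $\eta$. Suppose that $\langle\xi,\g\rangle=\la\cdot\g$ for all $\g$.
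Subtracting consecutive equations in Definition \ref{linked}, we see that
$\al$ is $\la$-linked if and only if $\xi\succeq\xi-\al$.

\begin{lemma}\label{lift}
Let $\eta=\xi-\al$, where $\al\in\N^I$ and $(\al,\ep_i)>0$.

{\rm (i)} If $\langle\xi,\ep_i\rangle\notin\Z$ and $s_i\xi\succeq s_i\eta$,
then $\xi\succeq\eta$.

{\rm (ii)} If $\langle\xi,\ep_i\rangle\in\Z$, and $\xi'\succeq\eta'$ for some
$\xi'\in\{\xi,s_i\xi\}$ and $\eta'\in\{\eta,s_i\eta\}$, then $\xi\succeq\eta$.
\end{lemma}

\begin{proof}
Consider a step $\zeta\to\zeta'$. If $\zeta-\zeta'=k\ep_i$, then
$\langle\zeta,\ep_i\rangle=k$ and $\zeta'=s_i\zeta$.
For any other step, we also have $s_i\zeta\to s_i\zeta'$.
Moreover, steps change $\langle\,\cdot\,,\ep_i\rangle$ by integers.

(i) No step from $s_i\xi$ to $s_i\eta$ is a multiple of $\ep_i$.
So we can apply $s_i$ to the whole sequence.

(ii) If $\langle\zeta,\ep_i\rangle\in\Z$, let $\zeta^+$ be the element of
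$\{\zeta,s_i\zeta\}$ whose pairing with $\ep_i$ is nonnegative, and let
$\zeta^-:=s_i\zeta^+$. Then $\zeta^+\succeq\zeta^-$.
We claim that $\zeta\to\zeta'$ implies $\zeta^\pm\succeq(\zeta')^\pm$.
This is clear if $\zeta'=s_i\zeta$. Otherwise, we have
$$ \zeta^+\succeq\zeta\succeq\zeta'\succeq(\zeta')^-,\qquad
\zeta^+\succeq s_i\zeta\succeq s_i\zeta'\succeq(\zeta')^-, $$
which gives the claim.

Hence $\xi^+\succeq\eta^+$ and $\xi^-\succeq\eta^-$.
If $\langle\xi,\ep_i\rangle\geq0$, then $\xi=\xi^+\succeq\eta^+\succeq\eta$.
If $\langle\xi,\ep_i\rangle<0$, then $\langle\eta,\ep_i\rangle<0$ as well, and
$\xi\succeq\xi^-\succeq\eta^-=\eta$.
\end{proof}

\subsection{}
{\bf Proof of Theorem \ref{nonzero}}:
Suppose $\al$ is $\la$-linked. We use induction on $r$; the case $r=0$ is
trivial. Let $\g=\be_1+\cdots+\be_{r-1}$. Then
$$ (\la-\widehat\g)\cdot\be_r=q(\al)-q(\g)-(\g,\be_r)=q(\be_r). $$
By Lemma \ref{onestep} and induction, the algebra
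$\RR_{\la-\widehat\g}(\be_r)\ot\RR_\la(\g)$ is nonzero.
By Lemma \ref{hc}, it receives a unital homomorphism from $\RR_\la(\al)$.
So $\RR_\la(\al)\neq0$.

Conversely, suppose $\RR_\la(\al)\neq0$. We use induction on the height.
Assume first that $(\al,\ep_i)\leq0$ for all $i$.
The restrictions $\be_1,\ldots,\be_r$ of $\al$ to the components of its
support lie in the fundamental region, and they are mutually orthogonal.
The algebra $\RR_\la(\al)$ is the tensor product of the $\RR_\la(\be_k)$,
so each $\be_k$ satisfies (\ref{casimir}). Hence $\al$ is $\la$-linked.

Now assume $h=(\al,\ep_i)>0$. Put $\xi=(\la,0)$ and $\eta=\xi-\al$,
so that $\langle s_i\xi,\g\rangle=r_i\la\cdot\g$.
If $\la_i\notin\{1,\ldots,h-1\}$, then Theorem \ref{reflection}(i) and
induction give $s_i\xi\succeq s_i\eta$.
If $\la_i=m\in\{1,\ldots,h-1\}$, then
$$ s_i\xi-\eta=\al-m\ep_i,\qquad \xi-s_i\eta=\al-(h-m)\ep_i. $$
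So Theorem \ref{reflection}(ii) and induction give $s_i\xi\succeq\eta$ or
$\xi\succeq s_i\eta$. In every case, $\xi\succeq\eta$ by Lemma \ref{lift}. \qed

\begin{corollary}\label{verma}
Assume $Q$ has no edge-loop. Let $\Lambda$ be a weight of its Kac--Moody
algebra which takes the value $\la_i-1$ on the $i$-th simple coroot, for all $i$.
Then $\RR_\la(\al)\neq0$ if and only if the simple module $L(\Lambda-\al)$ is a
subquotient of the Verma module $M(\Lambda)$.
\end{corollary}

\begin{proof}
By \cite[Theorem 2]{KK}, the latter holds if and only if
$\al=n_1\g_1+\cdots+n_r\g_r$, with positive roots $\g_k$ and positive integers
$n_k$ such that
$$ 2\Big(\Lambda+\rho-\sum_{l<k}n_l\g_l,\ \g_k\Big)=n_k(\g_k,\g_k)
\qquad (1\leq k\leq r). $$
These equations say that subtracting the $n_k\g_k$ in turn from $(\la,0)$ is a
sequence of steps.
\end{proof}

\begin{corollary}\label{scalar}
Assume $Q$ is finite Dynkin, or affine Dynkin with $\la\cdot\delta\neq0$.
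Then $\RR_\la(\al)=\C$ if $\al$ is $\la$-linked, and $\RR_\la(\al)=0$ otherwise.
\end{corollary}

\begin{proof}
Suppose the algebra is nonzero. By Theorem \ref{reflection}, it is isomorphic
to some $\RR_{\la'}(\al')$, where $(\al',\ep_i)\leq0$ for all $i$, and $\la'$ is
obtained from $\la$ by reflections. In the finite case, $\al'=0$.
In the affine case, $\al'\in\N\delta$ and $\la'\cdot\delta\neq0$,
so $\al'=0$ by (\ref{casimir}).
\end{proof}

\section{\bf Enveloping algebras and symplectic reflection algebras}

\subsection{}
In this subsection, we recall how the closure of a conjugacy class is
quantized, and we match the parameters with ours.

Let $\vec n=(n_1\geq\cdots\geq n_r)$ be a partition of $n$, let
$\sigma\in\C^r$, and put $d_j:=n_{j+1}+\cdots+n_r$.
Take the character of the block upper triangular subalgebra of $\gl_n$ which is
$\sigma_j-d_j$ times the trace on the $j$-th diagonal block, of size $n_j$.
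Let $M(\vec n,\sigma)$ be the $\gl_n$-module induced from it, and let
$K(\vec n,\sigma)\subset U(\gl_n)$ be its annihilator.
These ideals are the quantized conjugacy classes studied in \cite{Os},
and the $\sigma_j$ play the role of eigenvalues.

Consider the quiver with edges $a^{(j)}:j-1\to j$ for $1\leq j\leq r-1$, with
dimension $d_j$ at the vertex $j$. For $j\geq1$, put
$\la_j:=\sigma_j-\sigma_{j+1}$.
Let $\LL$ be the reduction of $D$ at the vertices $j\geq1$ only.
Let $X:=(a^{(1)})^*a^{(1)}$, where $X=0$ if $r=1$.
By (\ref{env}), there is a homomorphism $U(\gl_n)\to\LL$ which sends the matrix
units $E_{xy}$ to the entries of $\sigma_1-X$.

\begin{lemma}\label{leg}
This homomorphism identifies $\LL$ with $U(\gl_n)/K(\vec n,\sigma)$.
\end{lemma}

\begin{proof}
By Kraft and Procesi \cite{KP}, the corresponding classical reduction at $0$ is
identified by $X$ with the closure of a nilpotent orbit of dimension
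$n^2-\sum_jn_j^2$. So $U(\gl_n)\to\LL$ is onto, and the Gelfand--Kirillov
dimension of $\LL$ is at most this number.

Let $a^*_{xy}$ act on functions as $\partial/\partial a_{yx}$.
Let $\Delta_j$ be the minor formed by the last $d_j$ columns of
$a^{(j)}\cdots a^{(1)}$, and let $F$ be a local branch of
$\prod_j\Delta_j^{\la_j-n_{j+1}}$. For $j\geq1$, we have
$$ N^j_{xy}F=\delta_{xy}\big((\la_j-n_{j+1})-d_{j+1}+d_j-\la_j\big)F=0. $$
Hence $\LL$ acts on $U(\gl_n)F$. Here $E_{xy}$ acts by
$$ (\sigma_1-d_1)\delta_{xy}-\sum_za^{(1)}_{zy}\,\partial/\partial a^{(1)}_{zx}. $$
So $E_{xy}F=0$ if $x<y$, or if $x\neq y$ lie in the same block, and
$E_{xx}F=(\sigma_j-d_j)F$ for $x$ in the $j$-th block.
Thus $U(\gl_n)F$ is a nonzero quotient of $M(\vec n,\sigma)$.
The two are equal on the Zariski dense set of $\sigma$ for which
$M(\vec n,\sigma)$ is simple. The surjection $U(\gl_n)\to\LL$ is a
specialization of a surjection over the polynomial ring in the $\sigma_j$,
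and the kernel of the latter therefore annihilates the universal induced module.
So $\LL$ maps onto $U(\gl_n)/K(\vec n,\sigma)$ for every $\sigma$.

The last algebra has Gelfand--Kirillov dimension $n^2-\sum_jn_j^2$, twice that of
$M(\vec n,\sigma)$. The algebra $\LL$ is a reduction for a framed quiver, so it is a
domain by Theorem \ref{domain}. A proper quotient of it would have smaller
dimension. Hence the map is an isomorphism.
\end{proof}

\subsection{}
Take ideals $K_k=K(\vec n^{\,k},\sigma^k)$ of $U(\gl_n)$, for $k=1,\ldots,m$.
Let $Q$ be the star-shaped quiver obtained by gluing the $m$ corresponding
quivers at the vertex $0$, and let $\al$ be the resulting dimension vector.
Define $\la$ on the legs as above, and put
$\la_0:=n-\sum_k\sigma^k_1$.

The following theorem is the quantum analogue of the criterion in \cite{CB4}
for closures of conjugacy classes to contain matrices with sum zero.

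\begin{theorem}\label{ds}
The following are equivalent:
\begin{itemize}
\item[{\rm (i)}] Some module over $\bigotimes_{k=1}^m U(\gl_n)/K_k$ has a nonzero
vector which is invariant under the diagonal copy of $\gl_n$.
\item[{\rm (ii)}] The vector $\al$ is $\la$-linked.
\end{itemize}
\end{theorem}

\begin{proof}
Let $T$ be the tensor product in (i). Condition (i) says that
$1\notin T\gl_n$, that is, $(T/T\gl_n)^{GL_n}\neq0$.
By Lemma \ref{leg}, $T$ is the reduction of $D$ at all vertices other than $0$.
By the choice of $\la_0$, the entries of $N^0$ are the images of the matrix units
of the diagonal $\gl_n$. Hence $(T/T\gl_n)^{GL_n}=\RR_\la(\al)$, and
Theorem \ref{nonzero} applies.
\end{proof}

\subsection{}
Finally, let $Q$ be the McKay quiver of a nontrivial finite subgroup
$\Gamma\subset SL_2(\C)$, with extending vertex $0$.
Let $\A_{n,\la,\nu}$ be the algebra of \cite[Definition 2.1]{Ga}.
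Let $e\in\A_{n,\la,\nu}$ be the product of the idempotent of
$(0,\ldots,0)\in I^n$ and the symmetrizer of $S_n$.
By \cite[Theorem 3.5.2]{GG1}, $e\A_{n,\la,\nu}e$ is a spherical symplectic
reflection algebra for $S_n\ltimes\Gamma^n$.
Its one dimensional representations are called non-commutative points by
Cartaya and Griffeth \cite{CG}, who raise the problem of classifying them.

\begin{proposition}\label{points}
Assume $\la\cdot\delta\neq0$. Let $\al$ be $\la$-linked, with $n:=\al_0\geq1$.
Then $e\A_{n,\la-\ep_0,-1}e$ has a one dimensional representation.
\end{proposition}

\begin{proof}
We use a construction of the type considered by Montarani \cite{Mo}.
Let $V=\bigoplus_iV_i$, and
$$ L:=\big((D/J)\ot V^{\ot n}\ot(\det V_0)^{-1}\big)^G. $$
The group $S_n$ acts on $L$, and the matrices $b_p$ act by left multiplication.
The relations of $D$ give the relations of type (ii) in
\cite[Definition 2.1]{Ga}, with $\nu=1$.
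Let $f\in L$ lie in the component of $(j_1,\ldots,j_n)\in I^n$, and let $i=j_p$.
Moving the entries of $N^i$ to the right as in (\ref{moment}), we find
$$ (N^i)_p\,f=\Big(\al_i-\delta_{i0}+\sum_{\{k\neq p\mid j_k=i\}}s_{pk}\Big)f. $$
These are the relations of type (i) for the parameter $\la-\ep_0$.
After twisting the action of $S_n$ by the sign, $L$ becomes a module over
$\A_{n,\la-\ep_0,-1}$. Since $\bigwedge^nV_0=\det V_0$, we then have
$eL=\RR_\la(\al)$. This is one dimensional by Corollary \ref{scalar}.
\end{proof}

When $\al=b\be$ for a real root $\be$ with $\be_0=a$, linkage holds on the
hyperplane $\la\cdot\be=b$. This is the hyperplane which carries the modules of
\cite[\S6]{Ga} attached to $\be$ and the rectangle of height $a$ and width $b$.
Longer sequences of steps give non-commutative points on intersections of
hyperplanes. We have not proved that all non-commutative points arise from
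Proposition \ref{points}.

\end{document}
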